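# Kesten's theorem without irreducibility, proximality or positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the tail of the stationary solution of $x_{n+1}=A_{n+1}x_n+B_{n+1}$ for arbitrary, possibly singular, random matrices. We determine its order of magnitude in logarithmic mean. Under a non-arithmeticity condition, we give a necessary and sufficient condition for Kesten's Pareto asymptotics. We also prove that the tail is regularly varying outside a set of logarithmic density zero. This set is empty under mild conditions, but not always. For triangular matrices this decides the regular variation conjecture of Damek and Zienkiewicz: for two-sided tails it holds when the diagonal entries are distinct, and it is false in general.

## 1. Introduction

Let $(A_n,B_n)$ be i.i.d. copies of $(A,B)$, where $A$ is a real $d\times d$ matrix and $B\in V=\mathbb R^d$. Put
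$$G_n=A_1\cdots A_n,\qquad Z_n=\sum_{i=1}^nG_{i-1}B_i,\qquad k(s)=\lim_n(\mathbb E\|G_n\|^s)^{1/n}.$$
The stationary law is that of $X=\lim Z_n$. Write $F(t)=\mathbb P(|X|>t)$. Our standing assumptions are:

**(H1)** There are $0<\chi<p$ with $\mathbb E(\|A\|^p+|B|^p)<\infty$, $k(\chi)=1$, and $k(s)<1$ for $0<s<\chi$.

**(H2)** The law of $X$ is not carried by an affine hyperplane.

Condition (H2) is a normalization. The affine hull of the support of $X$ is invariant, so one can restrict the recursion to it and compute $k$ there.

### Previous results

Kesten [K] proved that $F(t)\sim ct^{-\chi}$ under positivity or density assumptions; see Goldie [Go] for $d=1$. Guivarc'h [Gu] and Guivarc'h–Le Page [GL] obtained convergence of $t^\chi\,\mathbb P(X/t\in\cdot)$ for invertible matrices generating a strongly irreducible and proximal semigroup. Guivarc'h [Gu, §6.2] notes that this condition is not necessary and excludes interesting cases.

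Separate theorems cover density conditions [AM], similarities [BDGHU], diagonal matrices [D], and nonnegative triangular matrices whose diagonal entries have distinct tail indices [MS]. For $2\times2$ triangular matrices with equal indices, factors $(\log t)^\beta$ with $\beta\in\{\chi/2,\chi,1\}$ appear [DZ, DM]. Without structural assumptions, a polynomial upper bound is known [KK].

Damek and Zienkiewicz [DZ, §1] conjectured that, for triangular matrices of any size, each coordinate of $X$ has a regularly varying tail. For $d\ge3$ with equal indices, [DM, §1] reports only non-matching upper and lower bounds, for nonnegative coefficients.

### New results

Let $\Gamma$ be the semigroup generated by the identity and the support of $A$, and let $\mathcal A$ be its linear span. Fix a maximal chain $0=V_0\subset V_1\subset\cdots\subset V$ of invariant subspaces. The irreducible representations $\pi_j$ of $\mathcal A$ on $V_j/V_{j-1}$ are the *blocks*. Define $k_j$ like $k$, with $\pi_jG_n$ in place of $G_n$. Call the block *critical* if $k_j(\chi)=1$, and let $n_c\ge1$ be the number of critical blocks. Put
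$$m(n)=\mathbb E\|G_n\|^\chi,\qquad M(u)=\max_{0\le n\le u}m(n).$$
The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to positive constant factors.

**Theorem A (size of the tail).** *Assume (H1) and (H2). For $t,u\ge1$,*
$$t^{-\chi}\lesssim F(t)\lesssim t^{-\chi}M(\log t),\qquad \frac1u\int_0^ue^{\chi v}F(e^v)\,dv\asymp M(u)\lesssim u^{(n_c-1)\max(1,\chi)}.$$
*In particular, $F(t)\asymp t^{-\chi}$ if and only if $M$ is bounded. If the critical blocks are pairwise non-isomorphic, then $F(t)\asymp t^{-\chi}M(\log t)$.*

Exact asymptotics require non-arithmeticity, already when $d=1$. Let $r_j(g)$ be the spectral radius of $\pi_jg$. Let $R_j(\varepsilon)$ be the set of numbers $\log r_j(g)$, where $g\in\Gamma$, $r_j(g)>0$, and every eigenvalue of $g$ of modulus $r_j(g)$ has argument in $[-\varepsilon,\varepsilon]$.

**(NA)** For each critical $j$, the set $\bigcap_{\varepsilon>0}\overline{R_j(\varepsilon)-R_j(\varepsilon)}$ generates a dense subgroup of $\mathbb R$.

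Since $0\in R_j(0)$, it suffices that $R_j(0)$ generate a dense subgroup, which is Kesten's form of the condition. Squaring matrices shows that (NA) holds in two standard cases:

- $\Gamma\subset GL(V)$ is strongly irreducible and proximal, and $d>1$ (by [Gu, Prop. 5.7]);
- $A$ is triangular, and $\log|A_{jj}|$ is non-arithmetic for each critical $j$.

Proximality is not required. By Kronecker's theorem, the condition for $j$ holds if there are $g,h\in\Gamma$ with $r_j(g),r_j(h)>1$ such that $\log r_j(g)/\log r_j(h)$ lies outside a countable set. That set is the field generated by the numbers $(\arg z)/\pi$, with $z$ a nonzero eigenvalue of $g$ or $h$.

A measure $\Lambda$ on $V\setminus\{0\}$ is *homogeneous* if $\Lambda(t\,\cdot)=t^{-\chi}\Lambda$ for all $t>0$.

**Theorem B (regular variation).** *Assume (H1), (H2) and (NA). There is a set $E$ with $\int_{E\cap[1,T]}dt/t=o(\log T)$ such that, as $t\to\infty$ outside $E$, all vague limit points of $\mathbb P(X/t\in\cdot)/F(t)$ on $V\setminus\{0\}$ are nonzero and homogeneous, and*
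$$F(\lambda t)/F(t)\to\lambda^{-\chi}\qquad(\lambda>0).$$
*One can take $E=\emptyset$ in each of the following cases:*

1. *$M$ is bounded;*
2. *the critical blocks are pairwise non-isomorphic;*
3. *$\Gamma$ contains a matrix that is diagonalizable over $\mathbb C$ and has no eigenvalue of modulus $0$ or $1$;*
4. *$\Gamma$ contains $g$ and $\lambda g$, with $g$ invertible and $0<\lambda\ne1$.*

**Theorem C (Kesten's theorem).** *Assume (H1), (H2) and (NA). Then $t^\chi\,\mathbb P(X/t\in\cdot)$ converges vaguely on $V\setminus\{0\}$ to a Radon measure if and only if*
$$\sup_n\mathbb E\|G_n\|^\chi<\infty .$$
*The limit is then nonzero and homogeneous, and $F(t)\sim ct^{-\chi}$ with $c>0$. The condition holds whenever $\Gamma$ is irreducible or completely reducible, and whenever $n_c=1$.*

**Corollary D.** *Let $A$ be triangular. Suppose that each $\log|A_{jj}|$ is non-arithmetic (given $A_{jj}\neq0$) and that $\mathbb E|A_{jj}|^{\alpha_j}=1$ with $\alpha_j>0$. Suppose also that $A$ and $B$ have a moment of order greater than $\max\alpha_j$. Let $\varphi$ be a linear form with $\varphi(X)$ non-constant.*

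*Then for some $j$, the tail $\mathbb P(|\varphi(X)|>t)$ is regularly varying of index $-\alpha_j$ outside a set of logarithmic density zero. If no two diagonal entries are almost surely equal, there is no exceptional set.*

**Theorem E (sharpness).** *There are triangular examples satisfying (H1), (H2) and (NA) with each of the following properties.*

1. *$d=4$, and neither $F$ nor the right tail of a certain coordinate is comparable to a regularly varying function.*
2. *$d=3$, $A$ takes four values, and $F(t)\asymp t^{-\chi}(\log t)^\beta$ for large $t$. Here $0<\chi<\beta<1$ can be prescribed.*
3. *$d=4$ and $E=\emptyset$, but $\mathbb P(X/t\in\cdot)/F(t)$ does not converge.*

Our moment assumption is slightly stronger than Kesten's. We do not study the positivity of one-sided tail constants. Example E(1) has unbounded coefficients, and we do not know whether $E$ can always be removed when $A$ is bounded.

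**Method.** Following Guivarc'h, we compare the law of $X$ at infinity with solutions of the linearized equation $\Lambda=\mu*\Lambda$, where $\mu$ is the law of $A$. We use no spectral gap and no Markov renewal theorem. Instead we insert elements of $\mathcal A$ far back in the random product and use extremality, in the spirit of Choquet–Deny [CD]. The proof of Lemma 2(b) is Feng's quasi-multiplicativity argument [F]. The stopping argument in Lemma 5 goes back to Grincevičius (see [Go]). For $d=2$, the role of $\chi$-th moments at times of order $\log t$ was observed in [DM].

## 2. Moments of the products

The ideal $J=\bigcap_j\ker\pi_j$ satisfies $J^d=0$. By Wedderburn's theorem, each $\pi_j(\mathcal A)$ is a simple algebra, and $\mathcal A/J$ is the product of these algebras, one for each isomorphism class of blocks. Lift the unit of the factor $\pi_j(\mathcal A)$ to an idempotent $e_j\in\mathcal A$, and a basis of that factor to elements $b_i\in e_j\mathcal Ae_j$. For every $a\in\mathcal A$ there are coefficients with
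$$\|\pi_ja\|\,e_j\equiv\sum_{i,i'}\alpha_{ii'}\,b_iab_{i'}\pmod J,\qquad|\alpha_{ii'}|\lesssim1.\tag{1}$$
Simplicity gives existence, and compactness of the unit sphere of $\pi_j(\mathcal A)$ gives the bound. For the same reasons,
$$\|x\|\|y\|\lesssim\sup_{\|a\|\le1}\|x\,\pi_j(a)\,y\|\qquad(x,y\in\pi_j(\mathcal A)).\tag{2}$$

**Lemma 1.** *Let the support of a random vector $\xi$ span a finite-dimensional normed space. There is $c>0$ such that $\mathbb P(|\phi(\xi)|\ge c\|\phi\|)\ge c$ for every linear map $\phi$ from that space to a normed space.*

*Proof.* By Hahn–Banach we may assume that $\phi$ is scalar and of norm one. Each such $\phi_0$ satisfies $\mathbb P(|\phi_0(\xi)|>2\varepsilon,\ |\xi|\le1/\varepsilon)\ge\varepsilon$ for some $\varepsilon>0$. This gives the bound near $\phi_0$, and compactness finishes the proof. ∎

Applied to $(1,X)$, the lemma gives, for every vector $y$ and linear map $g$,
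$$\mathbb P\big(|y+gX|\ge c(|y|+\|g\|)\big)\ge c.\tag{3}$$

Choose $\ell$ such that products of length at most $\ell$ span $\mathcal A$. Throughout, $H$ denotes an independent copy of $G_T$, where $T$ is independent and uniform on $\{0,\dots,\ell\}$. Lemma 1 applies to $H$ and gives the **insertion inequality**
$$\Phi(|\phi(a)|)\lesssim\mathbb E\,\Phi(\|a\|\,|\phi(H)|)\qquad(a\in\mathcal A).\tag{4}$$
It holds uniformly for linear maps $\phi$ on $\mathcal A$ and nondecreasing $\Phi\ge0$ with $\Phi(2r)\le2^p\Phi(r)$.

**Lemma 2.**

(a) *$k(s)=\max_jk_j(s)$ for $0<s\le p$.*

(b) *The moments $m_j(n)=\mathbb E\|\pi_jG_n\|^\chi$ are bounded, and $m_j(n)\ge1$ if $j$ is critical.*

(c) *$M(n)\lesssim n^{(n_c-1)\max(1,\chi)}$ for $n\geq 1$.*

(d) *$M(2n)\lesssim M(n)$.*

*Proof.* Write the matrices in block triangular form. Each block of $G_n$ is a sum over chains $j_1<\dots<j_i$ and lengths $n_1+\dots+n_i=n-i+1$. Each term is a product of independent diagonal runs of these lengths, separated by single off-diagonal factors. With $s'=\max(1,s)$, the triangle inequality gives
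$$(\mathbb E\|G_n\|^s)^{1/s'}\lesssim\sum_{\text{chains}}\ \sum_{\text{lengths}}\ \prod_l(\mathbb E\|\pi_{j_l}G_{n_l}\|^s)^{1/s'}.$$
This proves (a). It also shows that (b) implies (c), since non-critical factors decay exponentially.

For (b), the lower bound follows from submultiplicativity. For the upper bound, concatenate $K$ independent copies of $G_n$, separated by copies of $H$. By (2) and (4),
$$c^{K-1}m_j(n)^K\le\max_{i\le K(n+\ell)}m_j(i)\le e^{o(K)}.$$
Hence $m_j(n)\le1/c$.

For (d), let $\sigma$ be a linear projection of $\mathcal A$ with kernel $J$. By (b), $\mathbb E\|\sigma G_n\|^\chi\lesssim1$. Split $G_n=Y_1\cdots Y_d$ into factors of length at least $\lfloor n/d\rfloor$. Since $\prod_l(Y_l-\sigma Y_l)=0$, the matrix $G_n$ is a signed sum of products in which at least one $Y_l$ is replaced by $\sigma Y_l$. Applying (4) at the replaced factors gives
$$m(n)\lesssim M(n-\lfloor n/d\rfloor+d\ell).$$
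A bounded number of iterations proves (d). ∎

Decrease $p>\chi$ so that $k_j(p)<1$ for all non-critical $j$. Put
$$W=\{x:\ e_j\mathcal Ax=0\text{ for all critical }j\}.$$
This subspace is invariant, and its composition factors are non-critical. By Lemma 2(a), $\mathbb E\|G_n|_W\|^s\to0$ for $0<s\le p$. A bar denotes passage to $V/W$. Thus
$$|\bar x|\asymp\max_{j\text{ critical}}\ \sup_{\|a\|\le1}|e_jax|.$$

**Lemma 3.** *For $K\ge1$ and $x\in V$,*
$$\sum_{n=0}^K\mathbb E|\bar G_n\bar x|^\chi\gtrsim K|\bar x|^\chi,\qquad\qquad\sum_{n=0}^Km(n)\gtrsim KM(K).$$

*Proof.* Fix a critical $j$ and $n\ge1$. Take independent copies $Y_1,\dots,Y_d$ of $G_n$. Put $\rho_l=\|\pi_jY_l\|$, and let $\tilde Y_l$ be the right side of (1) for $a=Y_l$. Then $\prod_l(\tilde Y_l-\rho_le_j)=0$. So $\rho_1\cdots\rho_d\,e_j$ is a signed sum of products, each containing at least one $\tilde Y_l$.

Multiply this identity on the left by $e_j$, apply it to $ax$ with $\|a\|\le1$, and take $\chi$-th moments. Use $m_j(n)\asymp1$, and use (4) to replace the fixed elements of $\mathcal A$ following each $Y_l$ by a copy of $H$. This gives
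$$|e_jax|^\chi\lesssim\sum_{l=1}^d\sum_{i=0}^{d\ell}\mathbb E|\bar G_{ln+i}\bar x|^\chi .$$
Summing over $n\le(K-d\ell)/d$ proves the first claim for large $K$. For small $K$ the term $n=0$ suffices.

Let $\bar m(n)=\mathbb E\|\bar G_n\|^\chi$. The first claim gives $\sum_{n\le2K}\bar m(n)\gtrsim K\bar m(i)$ for all $i\le K$. Next,
$$\|g'g\|\le\|g'|_W\|\,\|g\|+\|g'\|\,\|\bar g\|.$$
Hence $m(n+n_0)\le\frac12m(n)+C\bar m(n)$ for a large fixed $n_0$, and so $M(K)\lesssim\max_{i\le K}\bar m(i)$. Lemma 2(d) now gives the second claim. ∎

## 3. A priori bounds

For $\chi/2\le s<\chi<q\le p$, put
$$\psi_{s,q}(x)=\min(|x|^s,|x|^q),\qquad\psi=\psi_{\chi/2,\,p},\qquad\omega(r)=r^{\chi/2}+r^p.$$
Let $Pf(x)=\mathbb Ef(Ax)$. All test functions vanish at $0$. Let $\mathcal C$ be the cone of measures $\Lambda$ on $V\setminus\{0\}$ such that $\Lambda(\psi)<\infty$ and $\Lambda(Pf)=\Lambda(f)$ for all Borel $f\ge0$.

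**Lemma 4.** *Let $\rho\in\mathcal C$, or let $\rho$ be the law of $X/t$ with $t\ge1$. Then*
$$\rho(\psi_{s,q})\le C_{s,q}\,\rho(|\bar x|>1).$$

*Proof. Step 1: expansion.* Let $(Y,Z)=(G_{T'},Z_{T'})$, with $T'$ independent and uniform on $\{0,\dots,n\}$. For $|\bar x|=1$, Lemma 3 gives $\mathbb E|\bar Y\bar x|^\chi\gtrsim1$, while $\mathbb E|\bar Y\bar x|^{\chi/2}\lesssim1/n$. By Hölder's inequality, $\mathbb E|\bar Y\bar x|^q\to\infty$ uniformly as $n\to\infty$. In particular $\mathbb E|\bar X|^q=\infty$, by (3) and stationarity. Fix $n$, and then $K\ge1$, such that for all unit $\bar x$,
$$\mathbb E\big[|\bar Y\bar x|^q;\ |\bar Y\bar x|\ge2,\ \|Y\|\le K,\ |Z|\le K\big]\ge2^{q+1}.\tag{5}$$

*Step 2: small values of $\bar x$.* We claim that
$$\int_{|\bar x|\le1}|\bar x|^q\,d\rho\lesssim\rho(|\bar x|>1).\tag{6}$$

For $\rho\in\mathcal C$, take the integrable function $f(x)=\min(|\bar x|^p/\varepsilon,|\bar x|^q,K^q)$. By (5), $Pf\ge2f$ on $\{|\bar x|\le1\}$. Stationarity gives $\int_{|\bar x|\le1}f\,d\rho\le K^q\rho(|\bar x|>1)$. Now let $\varepsilon\to0$.

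For $X$, take $f(x)=\min(|\bar x|,Kt)^q$. By (5), $\mathbb Ef(Yx+Z)\ge2|\bar x|^q$ when $K\le|\bar x|\le t$. Stationarity gives
$$\mathbb E\big[|\bar X|^q;\ K\le|\bar X|\le t\big]\le K^q+(Kt)^q\,\mathbb P(|\bar X|>t).$$
The left side tends to infinity with $t$. Therefore $t^{-q}\lesssim\mathbb P(|\bar X|>t)$, and (6) follows.

*Step 3: contraction.* Let $\Psi=\min(\psi_{s,q},\psi/\varepsilon)$ with $\varepsilon\le1$. This function is $\rho$-integrable and satisfies $\Psi(\lambda x)\le\omega(\lambda)\Psi(x)$. When $|x|>1$, it also satisfies $\Psi(\lambda x)\le(\lambda^{\chi/2}+\lambda^s)\Psi(x)$.

Write $I=\int\Psi(x)\,d\rho$ and $\bar I=\int\Psi(\bar x)\,d\rho$. Stationarity over $n$ steps gives
$$\bar I\le2^p\,\mathbb E(\|G_n\|^{\chi/2}+\|G_n\|^s)\,\bar I+C_n\int_{|\bar x|\le1}|\bar x|^q\,d\rho+C_nt^{-q}.$$
Splitting $x$ along $W\oplus W^\perp$, it also gives
$$I\le3^p\,\mathbb E\,\omega(\|G_n|_W\|)\,I+C_n\bar I+C_nt^{-q}.$$
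The terms $C_nt^{-q}$ come from $Z_n/t$ and are absent when $\rho\in\mathcal C$. Choose $n$ so that both leading coefficients are at most $1/2$. Step 2 yields $I\lesssim\rho(|\bar x|>1)$, uniformly in $\varepsilon$. Let $\varepsilon\to0$. ∎

In particular, for $t,\lambda\ge1$,
$$F(t)\asymp\mathbb P(|\bar X|>t)\asymp\mathbb E\psi(X/t),\qquad\lambda^{-q}\lesssim\frac{F(\lambda t)}{F(t)}\lesssim\lambda^{-s}.\tag{7}$$

## 4. Proof of Theorem A

Put $S=\sup_n\|G_n\|$ and $U(t)=\sum_{n\ge0}\mathbb P(\|G_n\|>t)$. By Markov's inequality, $U(t)\lesssim t^{-\chi/2}$ for all $t>0$.

**Lemma 5.** *For $t\ge1$, $F(t)\asymp\mathbb P(S>t)\asymp U(t)$.*

*Proof.* At a finite stopping time $\tau$ we have $X=Z_\tau+G_\tau X'$, with $X'$ an independent copy of $X$. So (3) and (7) give
$$\mathbb P\big(\sup_n(|Z_n|+\|G_n\|)>t\big)\lesssim F(t).\tag{8}$$
Once $\|G_n\|$ has entered $(t,2t]$, its expected number of visits to that interval is at most $U(1/2)$. Hence
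$$\mathbb P(S>t)\le U(t)\lesssim\sum_{i\ge0}F(2^it)\lesssim F(t).$$
Treating $y\le t$ and $y>t$ separately, we deduce from (7) that
$$U(t/y)\lesssim y^qF(t)\qquad(y\ge1,\ \chi<q\le p).\tag{9}$$

For the converse, let $\tau$ be the first $n$ with $|Z_n|>t/3$. If $|X|>t$, then $\tau<\infty$, and one of $|G_\tau X'|$ and $|G_{\tau-1}B_\tau|$ exceeds $t/3$. Using (8), we get
$$\mathbb P(|X|>t,\ S\le\delta t)\lesssim F(t)F\big(\tfrac1{3\delta}\big)+\mathbb E\Big[U\Big(\frac t{3|B|}\Big);\ |B|>\frac1{3\delta}\Big].$$
By (9), this probability is at most $F(t)/2$ for a small fixed $\delta$. So $F(t)\le2\,\mathbb P(S>\delta t)$, and (7) completes the proof. ∎

The lemma also applies to $V/W$, to a critical block, and to transposed matrices. In each case an independent Gaussian $B$ ensures (H2).

**Lower bound.** Let $\tau$ be the first $n$ with $\|G_n\|>t$, and put $\gamma=\mathbb E[\|G_\tau\|^\chi;\tau<\infty]$. Splitting at $\tau$ gives
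$$\sum_{n\le K}m(n)\le Ct^{\chi/2}+\gamma\sum_{n\le K}m(n).$$
Since $m(n)\ge1$, letting $K\to\infty$ shows that $\gamma\ge1$. By (9) with $q<p$,
$$t^{-\chi}\le\mathbb E\big[(\|G_\tau\|/t)^p;\tau<\infty\big]\lesssim\sum_n\mathbb E\big[(\|G_n\|/t)^p;\|G_n\|\le t\big]\lesssim\sum_{i\ge1}2^{-ip}U(2^{-i}t)\lesssim F(t).$$

**Upper bound.** Now let $\tau$ be the first $n$ with $\|\bar A_n\cdots\bar A_1\|>t$. Transposition does not change $U$, so (7) and Lemma 5 give $F(t)\asymp\mathbb P(\tau<\infty)$.

For $K=\lceil C\log t\rceil+1$ with $C$ large,
$$\mathbb P(K<\tau<\infty)\le\sum_{n>K}\mathbb E\|G_n\|^{\chi/2}\lesssim t^{-\chi}.$$
The strong Markov property and Lemma 3 give
$$Kt^\chi\,\mathbb P(\tau\le K)\lesssim\sum_{n\le2K}m(n).$$
By Lemma 2(d), $F(t)\lesssim t^{-\chi}M(\log t)$.

**The mean.** Only the lower bound remains. We have
$$\chi\int_0^ue^{\chi v}U(e^v)\,dv=\sum_n\mathbb E\big(\min(\|G_n\|,e^u)^\chi-1\big)^+\ge\sum_{n\le cu}\mathbb E\big(\|G_n\|^\chi-e^{(\chi-p)u}\|G_n\|^p-\|G_n\|^{\chi/2}\big).$$
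For small $c$, the subtracted terms have bounded sum. Lemmas 3 and 2(d) give the bound $\gtrsim uM(u)$ for large $u$. For bounded $u$, use $F(t)\gtrsim t^{-\chi}$.

**Non-isomorphic critical blocks.** In this case, for critical $j$, we have $e_jV\subset V_j$ and $e_jV_{j-1}=0$. So $e_jJe_j=0$, and (1) is an equality. Consequently
$$\|\pi_jg\|\sup_{\|a\|\le1}\|e_jag'\|\lesssim\sup_{\|a\|\le1}\|gag'\|\qquad(g,g'\in\mathcal A).$$
Fix $t,\lambda\ge1$. For some critical $j$, the quantity $\sup_{\|a\|\le1}\|e_jaG_n\|$ exceeds $ct$ at some time with probability $\gtrsim F(t)$. Concatenate three independent stretches of the product:

- one stopped when its $\pi_j$-norm exceeds $\lambda$, which happens with probability $\gtrsim\lambda^{-\chi}$ by the lower bound for the block;
- a copy of $H$;
- one stopped when the preceding quantity exceeds $ct$.

Lemma 1 gives $\mathbb P(S>c'\lambda t)\gtrsim\lambda^{-\chi}F(t)$. That is,
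$$(\lambda t)^\chi F(\lambda t)\gtrsim t^\chi F(t).\tag{10}$$
Thus $e^{\chi u}F(e^u)$ dominates its mean over $[0,u]$, which is $\asymp M(u)$. ∎

## 5. A Liouville theorem for the linearized equation

Write $\Lambda_n\to\Lambda$ if $\psi\Lambda_n\to\psi\Lambda$ weakly on $V\setminus\{0\}$. Let $\mathcal K=\{\Lambda\in\mathcal C:\Lambda(\psi)=1\}$. Lemma 4, with $s>\chi/2$ and $q<p$, gives tightness. For $f\in C_c(V\setminus\{0\})$, the function $Pf/\psi$ is bounded and continuous. Hence $\mathcal K$ is a compact metrizable convex set. By Choquet's theorem, each of its points is a mixture of extreme points.

If $f=\psi$ or $f\in C_c(V\setminus\{0\})$, then for every $\delta>0$,
$$|f(x+y)-f(x)|\le\delta\psi(x)+C_{f,\delta}\,\psi(y).\tag{11}$$
To see this, distinguish whether $|y|/|x|$, respectively $|y|$, is small or not.

### Insertion far back in the product

Fix $\Lambda\in\mathcal K$. Until Proposition 8, all constants are independent of $\Lambda$. For $a\in\mathcal A$ put
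$$\Lambda_{a,n}(f)=\frac1n\sum_{i<n}\int\mathbb Ef(G_iax)\,d\Lambda(x).$$
By (4), stationarity and Lemma 4, $\Lambda_{a,n}(\psi_{s,q})\lesssim\omega(\|a\|)$. This gives tightness. Together with (11), it also gives local equicontinuity of $a\mapsto\Lambda_{a,n}(f)$. So along one subsequence, $\Lambda_{a,n}\to\Lambda_a$ for every $a$.

Each $\Lambda_a$ lies in $\mathcal C$, because of the averaging. We have $\Lambda_1=\Lambda$, and $\Lambda_{\lambda a}$ is the image of $\Lambda_a$ under $x\mapsto\lambda x$. Stationarity, the averaging and dominated convergence give
$$\mathbb E\Lambda_{aG_n}=\Lambda_a=\mathbb E\Lambda_{G_na}.\tag{12}$$

Put $N(a)=\Lambda_a(\psi)$, and identify scalars with scalar matrices. Then $N(-a)=N(a)$, and for $f$ as in (11),
$$|\Lambda_{a+b}(f)-\Lambda_a(f)|\le\delta N(a)+C_{f,\delta}N(b).\tag{13}$$
Moreover,
$$N(a+b)\lesssim N(a)+N(b),\qquad N(bab')\lesssim N(\|b\|\|b'\|a),\tag{14}$$
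$$\min(\lambda^s,\lambda^q)N(a)\lesssim N(\lambda a)\lesssim\max(\lambda^s,\lambda^q)N(a)\qquad(\lambda>0).\tag{15}$$
The second part of (14) follows from (4) and (12). Inequality (15) is Lemma 4 for the measures $\Lambda_a$. In it, $s$ and $q$ can be taken arbitrarily close to $\chi$.

**Lemma 6.** *If $\Lambda$ is extreme in $\mathcal K$, there is a critical $j$ such that*
$$\Lambda_w=N(w)\Lambda\quad\text{and}\quad N(w)\asymp\|\pi_jw\|^\chi\qquad(w\in\Gamma).$$
*In particular, $N(\lambda w)=N(w)N(\lambda)$ for $\lambda>0$.*

*Proof.* Let $w$ lie in the support of $G_n$, and let $O$ be a neighbourhood of $w$. By (12),
$$\Lambda=\mathbb E[\Lambda_{G_n};G_n\in O]+\mathbb E[\Lambda_{G_n};G_n\notin O].$$
Both terms are in $\mathcal C$, so the first is proportional to $\Lambda$. Shrinking $O$ and using continuity gives $\Lambda_w=N(w)\Lambda$.

Let $j$ be least such that $V_j$ carries $\Lambda$. The image $\Lambda'$ of $\Lambda$ on $(V_j/V_{j-1})\setminus\{0\}$ is nonzero and stationary. Since
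$$\Lambda'(\psi)\le\mathbb E\,\omega(\|\pi_jG_n\|)\,\Lambda'(\psi)\quad\text{for all }n,$$
the block is critical.

Put $N'(a)=\int\psi(x\bmod V_{j-1})\,d\Lambda_a$. This depends only on $\pi_ja$, and $N'(1)>0$. It satisfies (14) by the same proof, and (15) by Lemma 4 for the block. By (1) and (14), $N'(a)\asymp N'(\|\pi_ja\|)$. With $\rho=\|\pi_jw\|$, we obtain
$$N'(\lambda\rho)\asymp N'(\lambda w)=N(w)N'(\lambda)\qquad(\lambda>0).$$
If $\rho=0$, then $N(w)=0$. Otherwise apply this with $\lambda=1,\rho,\dots,\rho^{K-1}$ and take $K$-th roots. By (15), $N'(\rho^K)^{1/K}\to\rho^\chi$. Hence $N(w)\asymp\rho^\chi$. ∎

Define
$$L_\Lambda(u)=e^{\chi u}\int\psi(e^{-u}x)\,d\Lambda(x)=e^{\chi u}N(e^{-u}).$$
This function need not be bounded. The next result says that it behaves like a power of a polynomial of degree less than $d$.

**Proposition 7.** *For $0<\eta\le1$ there is $C_\eta$ with the following property. Let $\Lambda\in\mathcal K$, let $I$ be an interval of length $R$, and let $v_1,\dots,v_d\in I$ be pairwise at least $\eta R$ apart. Then*
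$$\sup_IL_\Lambda\le C_\eta\sum_{l=1}^dL_\Lambda(v_l).$$
*In cases 3 and 4 of Theorem B, $L_\Lambda$ is bounded.*

*Proof.* The constants will be uniform, so we may assume that $\Lambda$ is extreme, with block $j$. Take $g\in\Gamma$ with $r=r_j(g)>0$. Then $\|\pi_jg^n\|\asymp n^\kappa r^n$ for some integer $\kappa\ge0$, and Lemma 6 gives
$$N(\lambda g^n)\asymp n^{\kappa\chi}r^{n\chi}N(\lambda).\tag{16}$$

Let $\Pi_<,\Pi,\Pi_>\in\mathbb R[g]\subset\mathcal A$ be the spectral projections of $g$ for the eigenvalues of modulus $<r$, $=r$ and $>r$. We can write $\Pi_>=c_ng^n$, with $c_n\in\mathcal A$ and $\|c_n\|\lesssim r_+^{-n}$ for some $r_+>r$. By (14)–(16),
$$N(\Pi_>)\lesssim n^{\kappa\chi}r^{n\chi}N(r_+^{-n})\to0.$$
So $N$ vanishes on $\mathcal A\Pi_>$. Also $\|g^n\Pi_<\|\lesssim r_-^n$ for some $0<r_-<r$. Hence $N(\lambda g^n\Pi_<)=o(r^{n\chi})N(\lambda)$, uniformly in $\lambda$. It follows that, for $n\ge n_0$, (16) holds with $g^n\Pi$ in place of $g^n$.

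The Jordan decomposition in the algebra $\mathbb R[g]\Pi$ gives $g\Pi=rOT$, where $T$ is unipotent and $\{O^n:n\in\mathbb Z\}$ is bounded. Take $\lambda=e^{-u}r^{-n}$, and remove $O^n$ using (14). We get
$$L_\Lambda(u+n\log r)\asymp n^{-\kappa\chi}e^{\chi u}N(e^{-u}T^n)\qquad(u\in\mathbb R,\ n\ge n_0).\tag{17}$$

We can choose $g$ with $r>1$. Otherwise the traces of $\pi_j(\Gamma)$ would be bounded. The trace form of a simple algebra is nondegenerate, so $\pi_j(\Gamma)$ itself would be bounded. Then $k_j(\chi)\le k_j(\chi/2)<1$, a contradiction.

By (15), $L_\Lambda$ changes by bounded factors over bounded distances. So we may assume that $\eta R$ is large. Put $K=\lceil R/\log r\rceil$. For a suitable $u$, we may round each point of $I$ to the form $u+n\log r$ with $K\le n\le2K$. The points $v_l$ give integers $n_l$ that are pairwise at least $\eta K/4$ apart.

The matrix $T^n$ is a polynomial in $n$ of degree less than $d$. Lagrange interpolation gives
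$$T^n=\sum_l\alpha_lT^{n_l},\qquad|\alpha_l|\le(4/\eta)^{d-1}\qquad(K\le n\le2K).$$
Now (14), (15) and (17) prove the inequality.

In case 3, use the given matrix as $g$. Then $\kappa=0$, $T=\Pi$ and $r\neq1$. The right side of (17) does not depend on $n$, so $L_\Lambda\asymp1$.

In case 4, Lemma 6 gives $N(g)N(\lambda t)=N(\lambda g)N(t)$ for all $t>0$, with $N(g)>0$. By (15), $N(\lambda g)/N(g)=\lambda^\chi$. So $L_\Lambda$ has period $\log\lambda$, and again $L_\Lambda\asymp1$. ∎

**Proposition 8.** *Assume (NA). If $\Lambda\in\mathcal K$ and $L_\Lambda$ is bounded on $(-\infty,0]$, then $\Lambda$ is homogeneous.*

*Proof.* Write $\Lambda$ as a mixture of extreme points $\Lambda'$. By Fatou's lemma, almost every $\Lambda'$ satisfies
$$\liminf_{n}\sum_{l=1}^dL_{\Lambda'}(-ln)<\infty.$$
Proposition 7 on $[-dn,dn]$ then shows that $L_{\Lambda'}$ is bounded on $\mathbb R$. So we may assume that $\Lambda$ is extreme, with block $j$, and that $L_\Lambda$ is bounded. Constants may now depend on $\Lambda$.

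For $f$ as in (11), put
$$Q(a)=\sup_{\lambda>0}\lambda^{-\chi}N(\lambda a),\qquad h_a(u)=e^{\chi u}\Lambda_{e^{-u}a}(f).$$
The function $Q$ is $\chi$-homogeneous, and $Q(a)\lesssim\|a\|^\chi$. By (13),
$$\sup_u|h_{a+b}(u)-h_a(u)|+|Q(a+b)-Q(a)|\le\delta Q(a)+C_{f,\delta}Q(b).\tag{18}$$
By (14), $\{Q=0\}$ is a two-sided ideal. By (18), $Q$ descends to a continuous function on the quotient algebra. Fix a norm $|\cdot|_*$ on this quotient. Then $Q\asymp|\cdot|_*^\chi$. For $w\in\Gamma$, Lemma 6 gives
$$Q(w)=N(w)Q(1)\asymp\|\pi_jw\|^\chi,\qquad h_w=\frac{Q(w)}{Q(1)}\,h_1.\tag{19}$$

Let $g$ be as in the definition of $R_j(\varepsilon)$, with $\varepsilon\le1$, and put $r=r_j(g)$. By (19), $g$ has spectral radius $r$ in the quotient. Its spectrum there consists of eigenvalues of $g$. So, in the quotient,
$$g^n=n^\kappa r^n(y_n+o(1)),\qquad y_n=\sum_le^{in\theta_l}c_l\not\equiv0,\qquad|\theta_l|\le\varepsilon.$$
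Bernstein's inequality gives
$$\sup_n|y_{n+1}-y_n|_*\le C\varepsilon\sup_n|y_n|_*$$
with an absolute constant $C$. Indeed, the difference is the convolution of $y$ with the Fourier coefficients of $(e^{i\theta}-1)\beta(\theta/\varepsilon)$, where $\beta$ is a fixed smooth cutoff equal to $1$ on $[-1,1]$. These coefficients have $\ell^1$ norm $O(\varepsilon)$.

By almost periodicity, $|y_n|_*$ exceeds half its supremum for arbitrarily large $n$. For such a large $n$,
$$|g^{n+1}-rg^n|_*\le3C\varepsilon\,|rg^n|_*.$$
Apply (18) with $a=rg^n$ and $a+b=g^{n+1}$. By (19),
$$h_a(u)=\frac{Q(a)}{Q(1)}h_1(u-\log r),\qquad h_{a+b}(u)=\frac{Q(a+b)}{Q(1)}h_1(u).$$
Since $h_1$ is bounded, dividing by $Q(a)$ gives
$$\sup_u|h_1(u)-h_1(u-\log r)|\lesssim\delta+C_{f,\delta}\,\varepsilon^\chi,$$
uniformly in $g$. So every element of $\bigcap_\varepsilon\overline{R_j(\varepsilon)-R_j(\varepsilon)}$ is a period of the continuous function $h_1$. By (NA), $h_1$ is constant. As $f$ is arbitrary, $\Lambda$ is homogeneous. ∎

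## 6. Proofs of Theorems B and C and Corollary D

### Theorem B

Let $\nu_u$ be the law of $e^{-u}X$, restricted to $V\setminus\{0\}$ and divided by $\mathbb E\psi(e^{-u}X)$. Put
$$L(u)=e^{\chi u}\,\mathbb E\psi(e^{-u}X)\asymp e^{\chi u}F(e^u).$$
By Lemma 4, the family $(\nu_u)_{u\ge0}$ is relatively compact. Since $\mathbb E\psi(B/t)\lesssim t^{-p}=o(F(t))$, stationarity and (11) give $\nu_u(Pf)-\nu_u(f)\to0$ for $f\in C_c(V\setminus\{0\})$. So all limit points as $u\to\infty$ lie in $\mathcal K$. Moreover, if $\nu_{u_k}\to\Lambda$, then
$$L(u_k+v)/L(u_k)\to L_\Lambda(v)\quad\text{locally uniformly in }v.\tag{20}$$

In each of cases 1–4, $L_\Lambda$ is bounded on $(-\infty,0]$ for every limit point $\Lambda$. This follows from Theorem A in case 1, from (10) in case 2, and from Proposition 7 in cases 3 and 4. By Proposition 8, all limit points are homogeneous.

In general, let $\mathcal O$ be an open neighbourhood of the set of homogeneous elements of $\mathcal K$, and fix $\eta>0$. There is $R$ such that $\nu_u\in\mathcal O$ whenever $u$ is large and
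$$\sup_{[u-R/2,\,u]}L\le2dC_\eta L(u).\tag{21}$$
Otherwise, letting $R\to\infty$ would produce a limit point contradicting Proposition 8.

By compactness and (20), the inequality of Proposition 7 holds for $L$, with constant $2C_\eta$, on all sufficiently distant intervals $I$ of length $R$. Hence the set
$$\{u\in I:\ 2dC_\eta L(u)<\sup_IL\}$$
does not contain $d$ points pairwise $\eta R$ apart. Its measure is therefore at most $2d\eta R$. All other points in the right half of $I$ satisfy (21).

Tiling a half-line by such right halves shows that $\{u:\nu_u\notin\mathcal O\}$ has upper density at most $4d\eta$. As $\eta$ is arbitrary, its density is zero. A diagonal argument over shrinking neighbourhoods gives the set $E$.

Finally, a homogeneous $\Lambda\in\mathcal K$ gives no mass to spheres centred at $0$, and $\Lambda(|x|>1)>0$. This yields both assertions of the theorem. ∎

### Theorem C

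Suppose that the convergence holds. By (7), $F(t)\lesssim\mathbb P(t<|X|\le Kt)$ for a large fixed $K$. So $F(t)\lesssim t^{-\chi}$, and $M$ is bounded by Theorem A. The sufficient conditions in the theorem follow from Lemma 2(b) and (c).

Now let $M$ be bounded, and put $\rho_t=t^\chi\,\mathbb P(X/t\in\cdot)$. By Theorem A and the proof of Theorem B, $\rho_{t_k}\to\Lambda$ along some sequence $t_k\to\infty$, with $\Lambda\in\mathcal C$ nonzero and homogeneous. It suffices to prove that
$$\sup_{R\ge1}|\rho_{Rt_k}(f)-\Lambda(f)|\to0\tag{22}$$
for Lipschitz $f$ with compact support in $\{|x|\ge2\}$. Scaling and tightness then give $\rho_t\to\Lambda$.

Put $v=\sum_{n\ge0}P^nf$ and $\delta=\min(1,\chi/2)$. Then $|v(x)|\lesssim|x|^{\chi/2}$, which justifies the integrations below. We also have $U(t)\lesssim t^{-\chi}$ for all $t>0$, so
$$|v(x)-v(y)|\lesssim|x-y|^\delta\sum_n\mathbb E\big[\|G_n\|^\delta;\ \|G_n\|(|x|+|y|)\ge2\big]\lesssim|x-y|^\delta(|x|+|y|)^{\chi-\delta}.\tag{23}$$

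Let $f_R=R^\chi f(\cdot/R)$ and $v_R=R^\chi v(\cdot/R)$. Choose a Lipschitz function $\theta$ equal to $0$ on $\{|x|\le1\}$ and to $1$ on $\{|x|\ge2\}$. Both $v_R$ and $\theta v_R$ satisfy the final bound in (23), uniformly in $R$. Define
$$\Phi_R(x)=\mathbb E\big[(\theta(Ax)-\theta(x))\,v_R(Ax)\big].$$
These functions are locally equicontinuous, and $|\Phi_R(x)|\lesssim\min(|x|^p,1)$. Therefore
$$\sup_R|\rho_{t_k}(\Phi_R)-\Lambda(\Phi_R)|\to0.$$

For $R\ge1$ we have $f_R=\theta\,(v_R-Pv_R)$. Stationarity and homogeneity of $\Lambda$ give $\Lambda(\Phi_R)=\Lambda(f_R)=\Lambda(f)$. Stationarity of $X$ gives
$$|\rho_t(f_R)-\rho_t(\Phi_R)|\lesssim\mathbb E\big[|B|^\delta(|AX|+|B|)^{\chi-\delta};\ |AX|+|B|\ge t\big],$$
where $X$ is independent of $(A,B)$. The right side does not depend on $R$. It tends to $0$ because $\mathbb E|X|^{\chi-\delta}<\infty$. Since $\rho_t(f_R)=\rho_{Rt}(f)$, this proves (22). ∎

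### Linear forms and Corollary D

Call a linear form $\varphi$ *cyclic* if $\ker\varphi$ contains no nonzero invariant subspace. Then $\sup_{\|a\|\le1}|\varphi(ax)|\gtrsim|x|$. Apply Lemma 1 to $H$ in the identity $X\overset d=HX'+Z_T$, and discard the event that $|Z_T|$ is large. This gives $\mathbb P(|\varphi(X)|>ct-C)\gtrsim F(t)$. By (7),
$$\mathbb P(|\varphi(X)|>t)\asymp F(t).\tag{24}$$
So homogeneous limit points give positive mass to $\{|\varphi|>1\}$, and none to its boundary. The scalar conclusions of Theorems A–C therefore hold for $|\varphi(X)|$ too. Adding a constant to $\varphi(X)$ does not affect them.

For Corollary D, restrict to the affine hull of the support of $X$. Then divide by the largest invariant subspace contained in $\ker\varphi$, so that $\varphi$ becomes cyclic. By the Jordan–Hölder theorem, the remaining blocks form a subfamily of the entries $A_{jj}$. By Lemma 2(a), (H1) holds with $\chi$ the least remaining $\alpha_j$. Conditions (H2) and (NA) hold as well. Theorem B applies, and distinct diagonal entries put us in case 2. ∎

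## 7. Proof of Theorem E

In all three examples, $B$ is standard Gaussian and independent of $A$. We use the Cramér–Lundberg estimate: a random walk $\sigma_n$ with bounded non-constant steps $\xi$ and $\mathbb Ee^{\chi\xi}=1$ satisfies $\mathbb P(\sup\sigma_n>u)\asymp e^{-\chi u}$ for $u\ge0$.

### Example 1: failure of regular variation

Take $\chi=1/10$, $p=1/9$ and $b_l=2^{100^l}$ for $l\ge1$. Let $\xi$ be as above, with a density. Independently, let $(\alpha,\beta)=(b_l^3,-b_l^4)$ with probability $b_l^{-1/2}$, and call this a jump of type $l$. With the remaining probability let $(\alpha,\beta)=(0,0)$.

On $V=\mathbb R[x,y]/(x^2,y^2)$, let $A$ be multiplication by
$$e^\xi(1+\xi y)(1+\alpha x+\beta xy).$$
This matrix is triangular, with all diagonal entries equal to $e^\xi$. All our hypotheses hold. Let $N_l(n)$ count the jumps of type $l$ up to time $n$. Then
$$G_n=e^{\sigma_n}\Big(1+\sigma_ny+x\sum_lN_l(n)b_l^3+xy\sum_lN_l(n)b_l^3(\sigma_n-b_l)\Big).$$
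The type-$k$ contribution to the last coefficient vanishes when $\sigma_n=b_k$. This produces a dip in the tail.

Write $b=b_k$ and $t_k=e^bb^{7/2}$. Fix an integer $K$ with $\sum_{n>Kb}\mathbb P(\|G_n\|>1)\lesssim e^{-2\chi b}$. Put
$$\zeta=N_k(Kb)/\sqrt b,\qquad D=b+\sum_{l\ne k}N_l(Kb)\,b_l^3(b+b_l).$$
Both variables are independent of the walk, and $\mathbb E\zeta=K$. Also,
$$\mathbb ED^\chi\lesssim(b^2b_{k-1}^3)^\chi+b\sum_{l>k}b_l^{4\chi-1/2}\lesssim b^{3\chi}.$$
For $n\le Kb$,
$$\|G_n\|\lesssim e^{\sigma_n}\big(b^{7/2}\zeta\,(1+|\sigma_n-b|)+D\big).$$
Note that $(1+z)e^{-z}\le2e^{-z/2}$ for $z\ge0$. So $\|G_n\|>t_k$ forces either $\sigma_n\ge b-2\log(1+C\zeta)$ or $De^{\sigma_n}\ge ct_k$. By Lemma 5,
$$F(t_k)\lesssim e^{-\chi b}\,\mathbb E(1+\zeta)^{2\chi}+t_k^{-\chi}\,\mathbb ED^\chi+e^{-2\chi b}\lesssim e^{-\chi b}.$$

Now fix $v\ge1$, and let $\tau$ be the first $n$ with $\sigma_n>b+v$. For large $k$, the event $cb\le\tau\le Kb$ has probability $\gtrsim e^{-\chi(b+v)}$. Given this event, with probability tending to one, $N_k(\tau)\ge c\sqrt b/2$ and $D\le b^{13/4}$. The coefficient of $xy$ then gives $\|G_\tau\|>\lambda t_k$, where $\lambda=c've^v$. Therefore
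$$\liminf_k\frac{F(\lambda t_k)}{F(t_k)}\gtrsim e^{-\chi v}\asymp v^\chi\lambda^{-\chi},$$
with constants independent of $v$.

If $F$ were comparable to a regularly varying function, the index would be $-\chi$ by Theorem A. The left side would then be $\lesssim\lambda^{-\chi}$, which is false for large $v$.

In this example $\mathcal A$ is the whole algebra $V$, so the coefficient of $xy$ is a cyclic form. By (24) and the symmetry of $X$, its right tail is comparable to $F$. This disproves the conjecture of [DZ] in its general form.

### Example 2: a continuum of logarithmic exponents

Let $\kappa=\chi/\beta\in(\chi,1)$. Take independent positive two-valued variables $a,\rho$ with $\mathbb Ea^\chi=\mathbb E\rho^\kappa=1$ and $\log a$ non-arithmetic. Put
$$A=a\begin{pmatrix}1&1&0\\0&\rho&1\\0&0&1\end{pmatrix}.$$
Then
$$\|G_n\|\asymp a_1\cdots a_nY_n,\qquad Y_n=\sum_{0\le i\le j\le n}\rho_{i+1}\cdots\rho_j.$$
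The variable $Y_n$ is at most a sum of $n+1$ scalar perpetuities, each with tail $\lesssim t^{-\kappa}$. Split each of them at height $n^{1/\kappa}$. Jensen's inequality for the small parts and subadditivity for the large parts give $\mathbb EY_n^\chi\lesssim n^\beta$. Theorem A now gives the upper bound on $F$.

For the lower bound, cut the walk $\sum\log\rho_i$ at its strict descending ladder times. The pieces are i.i.d. and have finite mean length. By optional stopping, each rises by $h$ with probability $\gtrsim e^{-\kappa h}$. Hence $\mathbb P(Y_n>n^{1/\kappa})\gtrsim1$.

Independently, $a_1\cdots a_n$ exceeds $t(\log t)^{-1/\kappa}$ at some time with probability $\gtrsim t^{-\chi}(\log t)^\beta$. This takes at least $c\log t$ steps. Since $Y_n$ is increasing, $\mathbb P(S>c't)\gtrsim t^{-\chi}(\log t)^\beta$. Lemma 5 concludes.

### Example 3: oscillating directions

Keep $\chi,p,\xi,b_l$ from Example 1, and let
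$$A=e^\xi\begin{pmatrix}1&\gamma_0\\0&1\end{pmatrix}\oplus e^\xi\begin{pmatrix}1&\gamma_1\\0&1\end{pmatrix}.$$
Here $\xi,\gamma_0,\gamma_1$ are independent. The variable $\gamma_i$ equals $b_l^3$ with probability $1/b_l$ for each $l\equiv i\pmod 2$, and equals $0$ otherwise. Since $\Gamma$ contains nontrivial scalar matrices, case 3 of Theorem B applies.

Let $M_i$ and $F_i$ refer to the two summands. At $n=b_k$ with $k\equiv i\pmod2$,
$$M_i(n)\gtrsim n^{3\chi},\qquad M_{1-i}(n)\lesssim(nb_{k-1}^3)^\chi+n\sum_{l>k}b_l^{3\chi-1}=o(n^{3\chi}).$$
By the mean formula in Theorem A, both $F_0/F_1$ and $F_1/F_0$ are unbounded. So each of the two planes carries a nonzero limit point of $\mathbb P(X/t\in\cdot)/F(t)$. ∎
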